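\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=27mm]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\renewcommand{\labelenumi}{\textup{(\roman{enumi})}}
\DeclareMathOperator{\Sw}{Sw}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Un}{U}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\GSp}{GSp}
\DeclareMathOperator{\GSO}{GSO}
\DeclareMathOperator{\GSpin}{GSpin}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\spe}{sp}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Gm}{\mathbb{G}_m}
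\newcommand{\cO}{\mathcal{O}}
\newcommand{\sss}{\mathrm{ss}}
\newcommand{\an}{\mathrm{an}}
\newcommand{\ab}{\lvert\cdot\rvert}
\newcommand{\wt}{\widetilde}

\title{On the formal degree conjecture for classical groups\\ in arbitrary characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The formal degree conjecture of Hiraga, Ichino and Ikeda is established for all discrete series representations of symplectic, special orthogonal and unitary groups over local fields of any positive characteristic, including $2$. The groups need not be quasi-split or tamely ramified. Together with the known $p$-adic case, this settles the conjecture for these groups over every non-archimedean local field. We also obtain it for $\GSp_{2n}$ and quasi-split $\GSO_{2n}$ over every such field, and for quasi-split $\SU_n$ in odd residue characteristic. The main step uses the $p$-adic formal degree formula itself to bound ramification uniformly along a family of close local fields.
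\end{abstract}

\section{Introduction}
Let $G$ be a connected reductive group over a non-archimedean local field $F$ of residue characteristic $p$. The Schur orthogonality relations for a discrete series representation $\pi$ of $G(F)$ contain a positive constant $\deg(\pi)$, the formal degree. Hiraga, Ichino and Ikeda \cite{HII} conjectured a formula for it in terms of the adjoint $\gamma$-factor of the $L$-parameter of $\pi$. We recall this formula in Section \ref{sec:FDC}.

By a \emph{classical group} we mean $G(V)=\Sp(V)$, $\SO(V)$ or $\Un(V)$. Here $V$ is a non-degenerate symplectic or quadratic space over $E=F$, or a non-degenerate hermitian space over a separable quadratic extension $E$ of $F$. A quadratic space is non-degenerate if its quadric is smooth, and we exclude the split $\SO_2$.

Extending a result of Oi \cite{Oi}, Mieda \cite{Mie} proved the conjecture for simple supercuspidal representations of $\Sp_{2n}$ and quasi-split $\SO_{2n}$ over $p$-adic fields with $p$ odd. The following is now known.

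\begin{thm}\label{thm:known}
The formal degree conjecture holds for all discrete series representations of $G(F)$ in these cases:
\begin{itemize}
\item $F$ has characteristic $0$ and $G$ is a classical group \textup{(Ichino--Lapid--Mao \cite{ILM}, Beuzart-Plessis \cite{BP1,BP2})};
\item $F$ has characteristic $p>2$ and $G$ is $\Sp_{2n}$, a split $\SO_n$, or $\GSp_4$ \textup{(Anantha Krishna B \cite{AK})}.
\end{itemize}
\end{thm}

This leaves out characteristic $2$, as well as unitary and non-split orthogonal groups in every positive characteristic. We remove these restrictions and add some related groups.

\begin{thm}[Theorems \ref{thm:main}, \ref{thm:sim} and \ref{thm:SU}]\label{thm:intro}
Let $F$ be any non-archimedean local field. The formal degree conjecture holds for all discrete series representations of the following groups over $F$:
\begin{itemize}
\item every classical group;
\item $\GSp_{2n}$ and every quasi-split $\GSO_{2n}$ $(n\ge2)$;
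\item every quasi-split $\SU_n$, provided that $p\ne2$.
\end{itemize}
\end{thm}

In positive characteristic the $L$-parameter of $\pi$ is the one determined by its Genestier--Lafforgue parameter \cite{GLa}. For classical groups we check that it exists and is discrete, and that the resulting packets have the expected size. Our $p$-adic input rests on the endoscopic classification \cite{Art,Mok}; see \cite{AGIKMS,HD} for the completion of its proof. We do not reach the conjecture for arbitrary $G$. In particular, nothing is proved here for exceptional groups or quaternionic forms.

To prove Theorem \ref{thm:intro}, we approximate a field $F$ of characteristic $p$ by $p$-adic fields $F_i$, and $G$ by classical groups $G_i$ over $F_i$. The theories of Deligne \cite{Del} and Kazhdan \cite{Kaz} compare only objects whose ramification is bounded independently of $i$. So we need the following statement, whose terms are defined in Section \ref{sec:close}.

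\begin{thm}[Theorem \ref{thm:bounded}]\label{thm:bounded-intro}
A sequence of discrete series representations $\pi_i$ of $G_i(F_i)$ has bounded level if and only if the sequence of their $L$-parameters has bounded depth.
\end{thm}

Ganapathy and Varma \cite{GV} obtained such bounds for split groups, under restrictions on $p$, by studying endoscopic transfer. For general classical groups the passage to function fields in \cite{AMS} is made under a hypothesis, and the general theorem of \cite{AK} assumes that the local Langlands correspondence is compatible with close fields.

We use the first part of Theorem \ref{thm:known} instead. A representation of bounded level has bounded formal degree, and hence bounded adjoint Swan conductor. Reading off a conductor from a formal degree is an idea found in \cite{GR,HO}. In the other direction, the Euler--Poincar\'e formula of \cite{SS} and a divisibility argument produce a subspace of bounded dimension that is stable under a maximal compact subgroup, and we apply Jordan's theorem to it. Neither the formal degree nor the adjoint representation detects twists by characters, and these twists can be arbitrarily ramified. We therefore run both arguments on a larger classical group.

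Section \ref{sec:close} sets up the comparison between $F$ and the $F_i$, and Section \ref{sec:bounded} proves Theorem \ref{thm:bounded-intro}. In Section \ref{sec:GL} we identify the limit of the $p$-adic parameters with the Genestier--Lafforgue parameter, by a variant of a global argument of Gan and Lomel\'{\i} \cite{GLo}. Theorem \ref{thm:intro} is deduced in Sections \ref{sec:FDC} and \ref{sec:sim}.

\medbreak
\noindent{\bfseries Notation}\quad
Representations are smooth and complex, and discrete series representations are irreducible. Parabolic induction and Jacquet functors $r_P$ are normalized. We write $\tau_1\times\dots\times\tau_r\rtimes\pi$ for induction from $\prod_j\GL_{d_j}(E)\times G(V)$ to $G(V\oplus\mathbb H^{\sum d_j})$, where $\mathbb H$ is the hyperbolic plane. Irreducible representations of the Weil group $W_E$ are identified with supercuspidal representations of the groups $\GL_d(E)$. The upper ramification groups are $\Gamma_F^m$, and $\nu_a$ is the $a$-dimensional irreducible representation of $\SL_2(\C)$.

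The additive character $\psi$ of a local field always has conductor $\cO$, the ring of integers. A reductive group carries the Haar measure $\lvert\omega\rvert$ of \cite{HII}. Here $\vol(\cO)=1$, and $\omega$ is pulled back, over a separable closure, from a generator of the invariant top forms on the Chevalley model.

\section{Classical groups over close local fields}\label{sec:close}
In Sections \ref{sec:close}--\ref{sec:GL} we put $F=k((t))$ and $q=\#k$, and $G=G(V)$ is a classical group over $F$. The results of this section are variants of those in \cite{Kaz,Ga2,AK}. We give proofs because we need Jacquet modules and measures for groups that are not quasi-split. Treating all the approximating fields at once is in the spirit of \cite{LH}.

For $i\ge1$ put $F_i=W(k)[1/p](\varpi_i)$, where $\varpi_i^i=p$. Then $\cO_{F_i}/\varpi_i^m\cong\cO_F/t^m$ for $m\le i$. Fix a non-principal ultrafilter on the positive integers. A statement holds for \emph{almost all} $i$ if it holds on a member of the ultrafilter, and we identify sequences that agree for almost all $i$. In particular, a sequence with values in a finite set is constant.

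Let $R$ be the ring of bounded sequences $(x_i)$ with $x_i\in F_i$. The isomorphisms above give a surjection $\spe\colon R\to F$ with $\lvert\spe(x)\rvert=\lim\lvert x_i\rvert$. Thus $R$ is local with residue field $F$. It is henselian, by Newton's lemma in each $F_i$.

Let $\mathcal X$ be a smooth affine $R$-scheme with special fibre $X$. Its equations define $F_i$-schemes $X_i$ for almost all $i$, and $\mathcal X(R)$ is the set of bounded sequences $(x_i)$ with $x_i\in X_i(F_i)$. The map $\spe\colon\mathcal X(R)\to X(F)$ is onto, and we call a preimage of $x$ a \emph{lift} of $x$. A compact open set $C\subset X(F)$ is cut out by a finite union of balls. Lifting their centres, we get compact open sets $C_i\subset X_i(F_i)$ with
\[
\spe^{-1}(C)=\{(x_i)\mid x_i\in C_i\}.
\]
To prove an inclusion of sets for almost all $i$, it suffices to prove it for the corresponding sets of sequences, since otherwise we could choose a counterexample for each $i$. For a group scheme, $\spe$ is a surjective homomorphism. Hence $C\mapsto C_i$ preserves compact open subgroups, and respects any given inclusion, intersection, product, conjugation or coset decomposition.

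Write $V=\mathbb H^r\oplus V_\an$ with $V_\an$ anisotropic. If $E\ne F$, lift an Eisenstein or unramified polynomial defining $E$ to $R$. Next lift the coefficients of the form on $V_\an$. We obtain a reductive $R$-group scheme $\mathcal G$ lifting $G$, and the $G_i$ are classical groups over $F_i$. The minimal parabolic subgroup $P_0=M_0U_0$, with $M_0(F)=(E^\times)^r\times G(V_\an)(F)$, lifts in the evident way. So do all standard parabolic and Levi subgroups.

We have $M_0(F)=\Lambda\times M_0^1$, where $M_0^1$ is compact and $\Lambda=(\varpi_E^\Z)^r$. A lift of $\varpi_E$ gives homomorphisms $\Lambda\to M_{0,i}(F_i)$, $a\mapsto a_i$, with image $\Lambda_i$. Let $M$ be a standard Levi subgroup of $G$, possibly $G$ itself.

\begin{lem}\label{lem:basic}
Each of the following holds for almost all $i$.
\begin{enumerate}
\item If a morphism $f$ of smooth affine $R$-schemes is smooth along a compact open set $C$, then $f_i(C_i)=f(C)_i$. If $f$ is \'etale and injective on $C$, then $f_i$ is injective on $C_i$.
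\item For a compact open set $C\subset M(F)$ we have $\vol(C_i)=\vol(C)$.
\item We have $M_{0,i}(F_i)=\Lambda_i\times(M_0^1)_i$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) Apply Hensel's lemma over $R$ to the fibres of $f$.

(ii) It is enough to treat a small open subgroup $C$. The form $\omega$ is defined up to sign \'etale locally on $R$, so $\omega^{\otimes2}$ is defined over $R$. Near the identity choose an \'etale map $u$ to affine space over $R$, and write $\omega^{\otimes2}=h\,(du)^{\otimes2}$ with $h$ invertible. Take $C$ so small that $u$ is injective and $\lvert h\rvert$ is constant on it. By (i), $u_i$ maps $C_i$ bijectively onto $u(C)_i$. This union of balls has the same volume as $u(C)$, and $\lvert h_i\rvert$ has the same constant value on $C_i$.

(iii) We must show that every sequence $g_i\in G(V_\an)_i(F_i)$ is bounded. Suppose that $g_ie$ is unbounded for a basis vector $e$, and rescale these vectors to have norm $1$. Their specialization is then a non-zero isotropic vector of $V_\an$, which is impossible.
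\end{proof}

Let $\Lambda^+\subset\Lambda$ be the finitely generated monoid of elements that are dominant for $M\cap P_0$. Choose a special maximal compact subgroup $K_0\supset M_0^1$ of $M(F)$ such that
\begin{equation}\label{eq:cartan}
M(F)=K_0\Lambda^+K_0=(M\cap P_0)(F)K_0 .
\end{equation}
Call an open normal subgroup $K$ of $K_0$ \emph{good} if it has an Iwahori decomposition for each standard parabolic subgroup, and conjugation by $\Lambda^+$ shrinks $K\cap U_0(F)$ and enlarges $K\cap\overline U_0(F)$. Good subgroups form a basis of neighbourhoods of $1$ (see \cite[I.2]{SS}). Their intersections with smaller standard Levi subgroups are good. The Hecke algebra $\mathcal H=\mathcal H(M(F),K)$ has the basis $T_g=\vol(KgK)^{-1}1_{KgK}$.

\begin{prop}\label{prop:hecke}
Let $K$ be good. For almost all $i$ there is an algebra isomorphism $\kappa_i\colon\mathcal H\to\mathcal H(M_i(F_i),K_i)$ induced by a bijection of double cosets that preserves volumes and inverses. If $(g_i)$ lifts $g$, then $\kappa_i(T_g)=T_{g_i}$ for almost all $i$. Moreover, for almost all $i$, the group $K_{0,i}$ is maximal compact and the analogue of \eqref{eq:cartan} holds over $F_i$.
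\end{prop}

\begin{proof}
The product $T_gT_h$ is the average of $T_{gxh}$ over $x\in K/(K\cap hKh^{-1})$. So any one polynomial relation among the $T_g$ holds among the $T_{g_i}$ for almost all $i$. The algebra $\mathcal H$ is finite over a finitely generated central subalgebra \cite{Ber}, hence finitely presented. We therefore get homomorphisms $\kappa_i$ such that, for each $g$, we have $\kappa_i(T_g)=T_{g_i}$ for almost all $i$.

Apply this to representatives of $K_0/K$, to generators of $\Lambda^+$, and to their inverses. For almost all $i$, the group $K_i$ inherits the Iwahori decompositions (Lemma \ref{lem:basic} (i)) and the contraction properties of the generators. Hence $T_{a_i}T_{b_i}=T_{a_ib_i}$ for all $a,b\in\Lambda^+$. For almost all $i$, it follows that $\kappa_i$ commutes with $T_g\mapsto T_{g^{-1}}$ and that
\[
\kappa_i(T_{xay})=T_{x_ia_iy_i}\qquad\text{for all $x,y\in K_0/K$ and all $a\in\Lambda^+$.}
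\]
The image of $\kappa_i$ is thus spanned by the double cosets in $Y_i=K_{0,i}\Lambda_i^+K_{0,i}$. This image is an algebra stable under inversion, so $Y_i$ is an open subgroup. By Lemma \ref{lem:basic} (iii) it contains $M_{0,i}(F_i)$. Conjugating $K_i$ by $\Lambda_i$, we see that it contains the whole big cell. Hence $Y_i=M_i(F_i)$, and $\kappa_i$ is onto.

If $x_ia_iy_i\in K_i$, then $a_i$ lies in a compact group, so $a=1$ and $xy\in K$. Thus $\kappa_i$ preserves the functional $f\mapsto f(1)$. Now $(T_gT_{h^{-1}})(1)$ equals $\vol(KgK)^{-1}$ if $KgK=KhK$, and vanishes otherwise. So $\kappa_i$ is injective on double cosets and preserves their volumes.

A compact subgroup containing $K_{0,i}$ corresponds under $\kappa_i$ to a compact subgroup containing $K_0$, so it equals $K_{0,i}$. Finally, \eqref{eq:cartan} gives $K_{0,i}a_i\subset(M_i\cap P_{0,i})(F_i)K_{0,i}$ for the generators $a$ of $\Lambda^+$. The set on the right is then stable under right multiplication by $Y_i$, so it is $M_i(F_i)$.
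\end{proof}

Let $\pi$ be an irreducible representation of $M(F)$, and let $K$ be good with $\pi^K\neq0$. Transporting $\pi^K$ by $\kappa_i$ gives irreducible representations $\pi_i$ of $M_i(F_i)$, which we call the \emph{lift} of $\pi$. A simple $\mathcal H$-module of given dimension is determined by the traces of finitely many elements. Consequently the lift is independent of $K$, and it is characterized by the following property: for each compact open set $C$, we have $\tr\pi_i(1_{C_i})=\tr\pi(1_C)$ for almost all $i$. This shows that lifting commutes with external tensor products, with twists by characters, and with automorphisms defined over $R$.

A sequence $(\pi_i)$ has \emph{bounded level} if there is a compact open subgroup $K$ such that $\pi_i^{K_i}\ne0$ for almost all $i$.

\begin{lem}\label{lem:lift}
\begin{enumerate}
\item Lifting is a bijection from the discrete series of $G(F)$ to the set of sequences of discrete series representations of $G_i(F_i)$ of bounded level. We have $\deg(\pi_i)=\deg(\pi)$ for almost all $i$.
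\item Let $P=MU$ be standard, and let $\pi$ and $\sigma$ be irreducible representations of $G(F)$ and $M(F)$. Then $\sigma$ occurs in $r_P(\pi)$ if and only if $\sigma_i$ occurs in $r_{P_i}(\pi_i)$ for almost all $i$.
\item If $(\sigma_i)$ has bounded level, then so does any sequence of irreducible subrepresentations of the representations parabolically induced from the $\sigma_i$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) Square-integrability and the formal degree can be read off from the numbers $\vol(KgK)$ and the matrix coefficients of the $T_g$ on $\pi^K$. These are preserved by $\kappa_i$. Only finitely many discrete series representations of $G(F)$ have $K$-fixed vectors \cite[VIII.1.2]{Wal}, which gives surjectivity.

(ii) Take a good $K$ such that $\pi^K\ne0$ and $\sigma^{K_M}\ne0$, where $K_M=K\cap M(F)$. Take $z\in\Lambda^+$ central in $M$ and strictly contracting $U$. By Jacquet's lemma \cite[\S4.1]{Cas}, $r_P(\pi)^{K_M}$ is the quotient of $\pi^K$ by the generalized kernel of $T_z$. If $m\in M(F)$ shrinks $K\cap U(F)$ and enlarges $K\cap\overline U(F)$, then $T_m$ acts on this quotient as $\delta_P(m)^{1/2}$ times the corresponding operator for $M$. The algebra $\mathcal H(M(F),K_M)$ is generated by finitely many such operators and the inverse of the one attached to $z$. The same description applies to their lifts for almost all $i$. Hence $r_P(\pi)^{K_M}$ and $r_{P_i}(\pi_i)^{K_{M,i}}$ correspond under the isomorphism of Proposition \ref{prop:hecke} for $M$.

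(iii) This follows from Frobenius reciprocity and the surjectivity in Jacquet's lemma.
\end{proof}

On the Galois side, Deligne \cite{Del} gives isomorphisms $W_{F_i}/\Gamma_{F_i}^m\cong W_F/\Gamma_F^m$ for $i\ge m$. They preserve Frobenius classes and ramification filtrations, and are compatible with class field theory and with finite extensions. They match extensions defined by sufficiently congruent Eisenstein or unramified polynomials, and hence the fibres of any finite \'etale $R$-algebra. In particular they match $E_i$ with $E$, and ${}^LG_i$ with ${}^LG$.

An $L$-parameter $\phi$ over $F$ therefore has a lift $(\phi_i)$, with the same centralizer and the same adjoint $L$-factor and conductor. For $\GL_d(E)$, lifting commutes with the local Langlands correspondence \cite[\S7]{Ga1}; note that our $\kappa_i$ agrees with Kazhdan's isomorphism on generators. A sequence of parameters has \emph{bounded depth} if, for some $m$, almost all of them are trivial on $\Gamma_{F_i}^m$.

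\section{Level and depth of discrete series representations}\label{sec:bounded}
We first recall the description of parameters in \cite[\S8]{GGP}. Let $N$ be the dimension of the standard representation of $\widehat G$. A parameter $\phi$ has a \emph{standard representation} $\Phi$, which is an $N$-dimensional conjugate self-dual representation of $W_E\times\SL_2(\C)$ whose sign is determined by $G$. It determines $\phi$, up to the outer automorphism if $G$ is even orthogonal. Let $e(\Phi)\in\{1,2\}$ be the number of classes of parameters with standard representation $\Phi$.

The parameter is discrete when $\Phi$ is a sum of distinct irreducible representations $\rho\boxtimes\nu_a$ of that same sign. Its centralizer $S_\phi\subset\widehat G$ is then an elementary abelian $2$-group of order at most $2^N$. We put $\overline S_\phi=S_\phi/Z(\widehat G)^{W_F}$ and $\phi^\sss(w)=\phi(w,\mathrm{diag}(\lvert w\rvert^{1/2},\lvert w\rvert^{-1/2}))$. The conjugate dual of $\tau$ is written $\tau^*$.

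The next theorem collects what we use in characteristic $0$. The correspondence and (i) are due to \cite{Art,Mok,KMSW,Moe,MR}, and (ii) is the first part of Theorem \ref{thm:known}. Parts (iii)--(v) belong to M{\oe}glin's description of the discrete series; see \cite{MT,Moe,Xu1} and \cite[\S3.4]{MR}.

\begin{thm}\label{thm:padic}
Let $G$ be a non-trivial classical group over a $p$-adic field. To each discrete series representation $\pi$ is attached the standard representation $\Phi_\pi$ of a discrete parameter $\phi_\pi$, with the following properties.
\begin{enumerate}
\item For a discrete parameter $\phi$, exactly $e(\Phi)\cdot\#\overline S_\phi$ representations $\pi$ satisfy $\Phi_\pi=\Phi$.
\item $\deg(\pi)=\lvert\gamma(0,\Ad\circ\phi_\pi,\psi)\rvert/\#S_{\phi_\pi}$.
\item If $\tau_1\boxtimes\dots\boxtimes\tau_r\boxtimes\pi_0$ occurs in a Jacquet module of $\pi$, with $\tau_j$ supercuspidal and $\pi_0$ in the discrete series, then $\Phi_\pi^\sss=\Phi_{\pi_0}^\sss\oplus\bigoplus_j(\tau_j\oplus\tau_j^*)$. If $\pi_0$ lives on a trivial group, then $\Phi_{\pi_0}$ means $1$ in the symplectic case and $0$ otherwise.
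\item If $a$ is maximal such that $\rho\boxtimes\nu_a\subset\Phi_\pi$, then $\rho\ab^{(a+1)/2}\rtimes\pi$ has a discrete series subrepresentation.
\item If $a>N$ and $1\boxtimes\nu_a$ has the sign of $\Phi_\pi$, then
\[
\ab^{(a+1)/2}\times\ab^{(a-1)/2}\times\dots\times\ab^{-(a-1)/2}\rtimes\pi
\]
has a discrete series subrepresentation $\Pi$ with $\Phi_\Pi=\Phi_\pi\oplus(1\boxtimes\nu_a)\oplus(1\boxtimes\nu_{a+2})$.
\end{enumerate}
\end{thm}

We return to the groups $G_i$. This section is devoted to the following result.

\begin{thm}\label{thm:bounded}
Let $\pi_i$ be a discrete series representation of $G_i(F_i)$ for almost all $i$. Then $(\pi_i)$ has bounded level if and only if $(\Phi_{\pi_i})$ has bounded depth.
\end{thm}

\begin{lem}\label{lem:gamma}
For a discrete parameter $\phi$ of $G_i$, the number $\lvert\gamma(0,\Ad\circ\phi,\psi)\rvert\,q^{-\Sw(\Ad\circ\phi)/2}$ lies between two positive constants depending only on $q$ and $N$.
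\end{lem}

\begin{proof}
We have $\lvert\varepsilon(0,\Ad\circ\phi,\psi)\rvert=q^{A/2}$, where the Artin conductor $A$ differs from the Swan conductor by at most $\dim G$ \cite[\S2]{GR}. The function $L(s,\Ad\circ\phi)^{-1}$ is a product of at most $\dim G$ factors $1-\zeta q^{-s-(b-1)/2}$. There is one for each summand $\xi\boxtimes\nu_b$ with $\xi$ unramified, and $\zeta=\xi(\mathrm{Frob})$ has absolute value $1$.

At $s=0$ and $s=1$, such a factor can be small only if $s=0$ and $b=1$. In that case $\zeta\ne1$, because $S_\phi$ is finite. Also $\xi|_{W_{E_i}}$ occurs in $\Phi\otimes\Phi^\vee$, so $\rho\otimes\xi\cong\rho'$ for two conjugate self-dual irreducible representations of dimension at most $N$. Taking conjugate duals gives $\rho\otimes\xi^2\cong\rho$. Taking determinants then shows that $\zeta$ has order at most $4N$, which bounds $\lvert1-\zeta\rvert$ from below.
\end{proof}

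\begin{lem}\label{lem:small}
Let $\Pi_i$ be discrete series representations of $G_i(F_i)$ with bounded formal degrees. Then they contain non-zero $K_{0,i}$-stable subspaces $W_i$ of bounded dimension.
\end{lem}

\begin{proof}
As $K_{0,i}$ is maximal compact, it is the stabilizer of a point of the building. Choose an alcove whose closure contains this point, and let $I^+\subset K_{0,i}$ be the pro-$p$ radical of its Iwahori subgroup. By \cite[III.4]{SS},
\[
\deg(\Pi_i)=\sum_{\mathfrak f}(-1)^{\dim\mathfrak f}\,\frac{\dim\Pi_i^{U_{\mathfrak f}}}{\vol(G_{\mathfrak f})}.
\]
Here $\mathfrak f$ runs over facets of the alcove representing the orbits of facets, $G_{\mathfrak f}\supset I^+$ is the stabilizer, and $U_{\mathfrak f}$ is a suitable open normal subgroup of $G_{\mathfrak f}$.

The parahoric subgroup has index at most $2$ in $G_{\mathfrak f}$, by the Kottwitz homomorphism. Its reductive quotient has at most $(q+1)^{\dim G}$ points. So $[G_{\mathfrak f}:I^+]\le c:=2(q+1)^{\dim G}$ for every facet of the alcove, and also $[K_{0,i}:I^+]\le c$.

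Let $d_i$ be the least dimension of an irreducible $I^+$-subrepresentation of $\Pi_i$. All these dimensions are powers of $p$, so $d_i$ divides every $\dim\Pi_i^{U_{\mathfrak f}}$. Hence $c!\,\vol(I^+)\deg(\Pi_i)$ is a positive integer divisible by $d_i$. Therefore
\[
d_i\le c!\,\vol(K_0)\deg(\Pi_i).
\]
Take for $W_i$ the $K_{0,i}$-span of a subrepresentation of dimension $d_i$.
\end{proof}

\begin{lem}\label{lem:kernel}
Assume that $V$ is isotropic and that the absolute root system of $G$ is irreducible. Let $T$ be the first factor $\mathrm{Res}_{E/F}\Gm$ of $M_0$, and put $T^1=\cO_E^\times\subset T(F)$. Let $W_i$ be representations of $K_{0,i}$ of bounded dimension, with kernels $L_i$. Then there is a compact open subgroup $K\subset G(F)$ such that $K_i\subset T^1_iL_i$ for almost all $i$.
\end{lem}

\begin{proof}
By Jordan's theorem there is an $n\ge1$ such that each finite group $K_{0,i}/L_i$ has a normal abelian subgroup of index dividing $n$. Let $\lambda\colon\Gm\to T$ be the inclusion. Put $x=\lambda(1+t)^n$, with lift $x_i=\lambda(1+\varpi_i)^n$. The image of $x_i$ lies in that abelian subgroup, so
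\begin{equation}\label{eq:comm}
[x_i,[x_i,h]]\in L_i\qquad(h\in K_{0,i}).
\end{equation}
The differential of $h\mapsto[x,[x,h]]$ at $1$ is $(\Ad x-1)^2$. Since $1+t$ is not a root of unity, its image $\mathfrak u$ is the sum of the non-zero weight spaces of $\lambda$ in $\Lie G$.

Let $\mathfrak a$ be the span of $\Ad(K_0)\mathfrak u$. It is $G$-stable, because $K_0$ is Zariski dense. Work over $\overline F$, with a maximal torus containing $T$. Every root has a Weyl conjugate that is non-trivial on $\lambda$, so $\mathfrak a$ contains all root spaces. Being an ideal, it also contains the differentials of all coroots. For each of $\Sp$, $\SO$ and $\GL$, the cocharacter lattice is generated by the coroots and $X_*(T)$. Hence $\Lie G=\Lie T+\mathfrak a$ in every characteristic.

We can thus choose $g_1,\dots,g_l\in K_0$ such that
\[
f\colon T\times G^l\to G,\qquad(y,h_1,\dots,h_l)\mapsto y\prod_jg_j[x,[x,h_j]]g_j^{-1}
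\]
is smooth at the identity. Let $C\subset T^1\times K_0^l$ be a compact open neighbourhood of the identity along which $f$ is smooth. Then $f(C)$ contains a compact open subgroup $K$. Lift the $g_j$, and thereby $f$, to $R$. Lemma \ref{lem:basic} (i) and \eqref{eq:comm} give $K_i\subset f_i(C_i)\subset T_i^1L_i$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:bounded}]
Fix $a>N+2$ of the parity required in Theorem \ref{thm:padic} (v), and put $G'=G(V\oplus\mathbb H^{a+1})$. Let $P'$ be its standard parabolic subgroup with Levi factor $M'=(\mathrm{Res}_{E/F}\Gm)^{a+1}\times G$. That theorem gives discrete series representations $\Pi_i$ of $G'_i(F_i)$ contained in the representations induced from $\sigma_i=\chi_i\boxtimes\pi_i$, where the $\chi_i$ are unramified characters.

On $W_{E_i}$, the representation $\Ad\circ\phi_{\Pi_i}$ is $\wedge^2\Phi_{\Pi_i}$, $\mathrm{Sym}^2\Phi_{\Pi_i}$ or $\Phi_{\Pi_i}\otimes\Phi_{\Pi_i}^\vee$. It contains $\Phi_{\pi_i}$, because $\Phi_{\Pi_i}$ restricts to the sum of $\Phi_{\pi_i}$ and some trivial characters. The largest break of a representation is at most its Swan conductor, which in turn is at most the largest break times the dimension. So $(\Phi_{\pi_i})$ has bounded depth if and only if $\Sw(\Ad\circ\phi_{\Pi_i})$ is bounded. By Theorem \ref{thm:padic} (ii) and Lemma \ref{lem:gamma}, this holds if and only if $\deg(\Pi_i)$ is bounded.

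Suppose that $(\pi_i)$ has bounded level. Then so has $(\Pi_i)$ by Lemma \ref{lem:lift} (iii), and $\deg(\Pi_i)$ is bounded by Lemma \ref{lem:lift} (i).

Conversely, suppose that $\deg(\Pi_i)$ is bounded. Apply Lemmas \ref{lem:small} and \ref{lem:kernel} to $G'$ to obtain $W_i\subset\Pi_i$, $L_i$ and $K$. Regard the elements of $W_i$ as $\sigma_i$-valued functions on $G'_i(F_i)=P'_i(F_i)K_{0,i}$. Since $W_i$ is $K_{0,i}$-stable, it contains a function $w$ with $w(1)\ne0$. The vector $w(1)$ is fixed by $L_i\cap M'_i(F_i)$. It is also fixed by $T_i^1$, as $\chi_i$ is unramified. Hence it is fixed by $K_i\cap M'_i(F_i)$, and $(\pi_i)$ has bounded level.
\end{proof}

\section{Comparison with the Genestier--Lafforgue parameters}\label{sec:GL}
Fix a prime $\ell\neq p$ and an isomorphism $\overline{\mathbb Q}_\ell\cong\C$. Genestier and Lafforgue \cite{GLa} attach a semisimple parameter $\mathcal L(\pi)\colon W_F\to{}^LG$ to every irreducible representation of a reductive group over $F$. It is compatible with parabolic induction, products, twists by characters, homomorphisms with normal image, and the global parameters of \cite{Laf}. For $\GL_d(E)$ it is the semisimplification of the usual parameter. For our classical group $G$, let $\Psi_\pi$ be the standard representation of $\mathcal L(\pi)$.

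Let $\pi$ be a discrete series representation of $G(F)$ with lift $(\pi_i)$. By Theorem \ref{thm:bounded}, the parameters $\phi_{\pi_i}$ come from discrete parameters over $F$ that are trivial on a fixed $\Gamma_F^m$. There are only finitely many of these. Indeed, irreducible representations of $W_E$ of bounded dimension and conductor are finite in number up to unramified twist, and only finitely many such twists are conjugate self-dual. So $(\Phi_{\pi_i})$ is the lift of the standard representation $\Phi_\pi$ of one discrete parameter over $F$.

\begin{thm}\label{thm:GL}
We have $\Phi_\pi^\sss\cong\Psi_\pi$.
\end{thm}

The proof uses Harish-Chandra's function $\mu$, the inverse of the composite of two opposite standard intertwining operators. It is a product of corank-one factors attached to the supercuspidal support \cite[IV.3]{Wal}. For a unitary supercuspidal representation $\sigma$ of a maximal Levi subgroup, with unramified twists $\sigma_s$, we need the following facts \cite[\S1]{Sil}.
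\begin{itemize}
\item The function $\mu(\sigma_s)$ is constant unless a non-trivial element of the relative Weyl group preserves the inertial class of $\sigma$.
\item At a real point $s\ne0$ it has no zero, and it has a pole exactly when the representation induced from $\sigma_s$ is reducible.
\end{itemize}
The next proposition follows the method of \cite{GLo}. Since we need only zeros and poles, the other ramified places can be removed by a twist. This lets us treat every $V$.

\begin{prop}\label{prop:mu}
Let $G\ne1$, let $\pi$ be supercuspidal, and let $\rho$ be an irreducible conjugate self-dual representation of $W_E$. Let $m(x)$ be the multiplicity of $\rho\ab^x$ in $\Psi_\pi$. Then the order of $\mu(\rho\ab^s\boxtimes\pi)$ at a real point $s\ge1$ is $2m(s)-m(s-1)-m(s+1)$.
\end{prop}

\begin{proof}
Regard $F$ as the completion of $\mathbf F=k(t)$ at a place $v$. Any form close enough to the given one is similar to it, so $E$ and $G$ come from an extension $\mathbf E$ and a classical group $\mathbf G$ over $\mathbf F$. Put $d=\dim\rho$. The central character of $\rho$ has finite order. By Poincar\'e series (see \cite{GLo}), $\rho\boxtimes\pi$ is the component at $v$ of a cuspidal automorphic representation $\mathcal A$ of the Levi subgroup $\mathrm{Res}_{\mathbf E/\mathbf F}\GL_d\times\mathbf G$, with central character of finite order.

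Let $\Sigma$ be a global parameter of $\mathcal A$, and $\Sigma_s$ its twist by $\lvert\det\rvert^s$. Let $r$ be the representation of the $L$-group of the Levi subgroup on the dual nilpotent radical. For each place $w$ put
\[
\mu_w(s)=\mu(\mathcal A_w\lvert\det\rvert^s),\qquad
\gamma_w(s)=\gamma(0,r\circ\Sigma_{s,w})\,\gamma(0,r^\vee\circ\Sigma_{s,w}).
\]
The choices of additive characters and measures do not affect zeros and poles. Let $S\not\ni v$ be a finite set of places such that all data are unramified outside $S\cup\{v\}$. The functional equation of global intertwining operators \cite[IV.1.10]{MW} and the Gindikin--Karpelevich formula express $\prod_{w\in S\cup\{v\}}\mu_w(s)$, up to a constant, as
\[
\frac{L^{S\cup\{v\}}(0,r\circ\Sigma_s)\,L^{S\cup\{v\}}(0,r^\vee\circ\Sigma_s)}{L^{S\cup\{v\}}(1,r^\vee\circ\Sigma_s)\,L^{S\cup\{v\}}(1,r\circ\Sigma_s)} .
\]
By Grothendieck's functional equation, this has the same divisor as $\prod_{w\in S\cup\{v\}}\gamma_w(s)$.

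Now twist $\mathcal A$ by $\chi\circ\det$, where $\chi$ is a Hecke character of $\mathbf E$ of finite order with $\chi_v=1$. We require $\chi$ and $\chi/\chi^*$ to be highly ramified at every place above $S$. This is possible, since finite-order components can be prescribed at finitely many places.

At $w\in S$, the representation $r\circ\Sigma_w$ then has no inertia invariants, so $\gamma_w$ has trivial divisor. Consider a reflection occurring in the product formula for $\mu_w$. It exchanges a twisted $\GL$-factor of the supercuspidal support either with an untwisted one or with the conjugate dual of a twisted one. For reasons of depth it cannot preserve the inertial class. So $\mu_w$ is constant.

The twist may also introduce ramification at finitely many places outside $S\cup\{v\}$. There the group is unramified and $\mathcal A_w$ is a constituent of a principal series. The rank-one computations for $\SL_2$ and $\SU_3$ (see \cite{KS,GLo}) show that $\mu_w$ and $\gamma_w$ have the same divisor at these places. Running the argument above with these places included, we conclude that $\mu_v$ and $\gamma_v$ have the same divisor.

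The $\gamma$-factors depend only on semisimplifications, and that of $r\circ\Sigma_{s,v}$ is
\[
\mathrm{Ind}_{W_E}^{W_F}(\rho\ab^s\otimes\Psi_\pi^\vee)\oplus Q(\rho)\ab_F^{2s},
\]
where $Q$ is $\wedge^2$, $\mathrm{Sym}^2$ or an Asai representation. As $\rho$ is unitary, the second summand contributes only at $\mathrm{Re}\,s\in\{0,\pm1/2\}$. The first contributes $\gamma(s,\rho\otimes\Psi_\pi^\vee)$ and $\gamma(-s,\rho^\vee\otimes\Psi_\pi)$. Their orders are $m(s)-m(s-1)$ and $m(s)-m(s+1)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:GL}]
First let $\pi$ be supercuspidal. We may assume $G\neq1$. Let $\rho\boxtimes\nu_a\subset\Phi_\pi$ with $a$ maximal for this $\rho$, and put $s_0=(a+1)/2$. By Theorem \ref{thm:padic} (iv), $\rho_i\ab^{s_0}\rtimes\pi_i$ has a discrete series subrepresentation. By Lemma \ref{lem:lift}, these form the lift of a discrete series representation having $\rho\ab^{s_0}\boxtimes\pi$ in its Jacquet module. So $\rho\ab^{s_0}\rtimes\pi$ has a discrete series subquotient, and it is reducible because its Langlands quotient is not tempered. Thus $\mu$ has a pole at $s_0$.

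Put $D(s)=m(s-1)-m(s)$. Proposition \ref{prop:mu} gives $D(s)\ge D(s+1)$ for all real $s\ge1$, with strict inequality at $s_0$. Since $D(s)=0$ for large $s$, we get
\[
m(s_0-j)\ge j\qquad(j\in\Z,\ 0\le j\le s_0).
\]
On the other hand, $\Phi_\pi$ is multiplicity free, so $\rho\ab^{s_0-j}$ occurs at most $j$ times in $\Phi_\pi^\sss$. Both $\Phi^\sss_\pi$ and $\Psi_\pi$ are conjugate self-dual, so the same comparison holds for negative exponents. Letting $\rho$ vary, we obtain $\Phi_\pi^\sss\subset\Psi_\pi$. Both sides have dimension $N$, so they are equal.

In general, choose a supercuspidal constituent $\tau_1\boxtimes\dots\boxtimes\tau_r\boxtimes\pi_0$ of a Jacquet module of $\pi$. Lemma \ref{lem:lift} (ii) and Theorem \ref{thm:padic} (iii) give $\Phi_\pi^\sss=\Phi_{\pi_0}^\sss\oplus\bigoplus_j(\tau_j\oplus\tau_j^*)$. This equals $\Psi_\pi$, by the supercuspidal case and the compatibility of $\mathcal L$ with parabolic induction.
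\end{proof}

\section{The formal degree conjecture for classical groups}\label{sec:FDC}
Let us now state the conjecture. Let $G$ be any connected reductive group over a non-archimedean local field $F$, and $A$ its maximal split central torus. For a unit vector $v$ in a discrete series representation $\pi$, we have
\[
\int_{G(F)/A(F)}\lvert(\pi(g)v,v)\rvert^2\,dg=\deg(\pi)^{-1}.
\]
The local Langlands correspondence should attach to $\pi$ a discrete parameter $\phi_\pi$ and an irreducible representation $\rho_\pi$ of a component group. This group is $S_{\phi_\pi}$ for classical groups, and $\overline S_{\phi_\pi}$ for quasi-split groups. Let $S_\phi^\natural$ be the centralizer of $\phi$ in the dual group of $G/A$, and let $\Ad$ act on the Lie algebra of that dual group.

\begin{conj}[{\cite[Conjecture 1.4]{HII}}]\label{conj}
We have
\[
\deg(\pi)=\frac{\dim\rho_\pi}{\#S^\natural_{\phi_\pi}}\,\lvert\gamma(0,\Ad\circ\phi_\pi,\psi)\rvert .
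\]
\end{conj}

For a classical group, $A=1$ and $S_\phi^\natural=S_\phi$ is abelian. So $\dim\rho_\pi=1$, however the members of a packet are labelled. The next theorem therefore proves Conjecture \ref{conj} for all classical groups not covered by Theorem \ref{thm:known}.

\begin{thm}\label{thm:main}
Let $G$ be a classical group over a local field $F$ of characteristic $p>0$.
\begin{enumerate}
\item For each discrete series representation $\pi$ of $G(F)$ there is a discrete parameter $\phi_\pi$, unique up to $\widehat G$-conjugacy, with $\phi_\pi^\sss=\mathcal L(\pi)$.
\item Each discrete parameter $\phi$ arises from exactly $\#\overline S_\phi$ discrete series representations.
\item We have $\deg(\pi)=\lvert\gamma(0,\Ad\circ\phi_\pi,\psi)\rvert/\#S_{\phi_\pi}$.
\end{enumerate}
\end{thm}

\begin{proof}
We may assume $G\ne1$.

(i) Let $\phi$ be a discrete parameter with standard representation $\Phi_\pi$. By Theorem \ref{thm:GL}, $\phi^\sss$ and $\mathcal L(\pi)$ have the same standard representation. They are therefore conjugate, after applying the outer automorphism to $\phi$ if necessary. Uniqueness holds because an essentially tempered parameter is determined by its semisimplification \cite[\S3]{GHS}.

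(ii) Let $\Phi$ be the standard representation of $\phi$. For almost all $i$, Theorem \ref{thm:padic} (i) gives $e(\Phi)\cdot\#\overline S_\phi$ discrete series representations of $G_i(F_i)$ attached to $\Phi_i$. Every sequence of them has bounded level, by Theorem \ref{thm:bounded}. By Lemma \ref{lem:lift} (i), exactly $e(\Phi)\cdot\#\overline S_\phi$ discrete series representations of $G(F)$ satisfy $\Phi_\pi=\Phi$. If $e(\Phi)=2$, conjugation by a reflection in $\mathrm O(V)(F)$ exchanges the fibres over the two parameters. Each fibre thus has $\#\overline S_\phi$ elements.

(iii) For almost all $i$, the parameters $(\phi_\pi)_i$ and $\phi_{\pi_i}$ agree up to the outer automorphism. So $\phi_\pi$ and $\phi_{\pi_i}$ have isomorphic centralizers, and the same adjoint $L$-factor and conductor. These determine $\lvert\gamma(0,\Ad\circ\phi_\pi,\psi)\rvert$. Lemma \ref{lem:lift} (i) and Theorem \ref{thm:padic} (ii) now give
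\[
\deg(\pi)=\deg(\pi_i)=\frac{\lvert\gamma(0,\Ad\circ\phi_{\pi_i},\psi)\rvert}{\#S_{\phi_{\pi_i}}}=\frac{\lvert\gamma(0,\Ad\circ\phi_\pi,\psi)\rvert}{\#S_{\phi_\pi}}.\qedhere
\]
\end{proof}

\begin{rem}
In characteristic $2$ the conjecture follows for $\GSpin(V)$ as well, when $\dim V\ge3$. Squaring is then a closed embedding of $F^\times$ into itself, so every unitary character of $F^\times$ is a square. The spinor norm restricts to squaring on the central $\Gm$. Hence every discrete series representation of $\GSpin(V)(F)$ is a twist of one inflated from $\SO(V)(F)$, and twisting changes neither side of Conjecture \ref{conj}.
\end{rem}

\section{Similitude groups and special unitary groups}\label{sec:sim}
In this section $F$ has arbitrary characteristic. We argue by restriction, as was done for $\SL_n$ in \cite{HII}. Consider an exact sequence
\[
1\to G\to\wt G\xrightarrow{\lambda}D\to1,
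\]
where $(G,\wt G,D)$ is $(\Sp_{2n},\GSp_{2n},\Gm)$, $(\SO_{2n},\GSO_{2n},\Gm)$ or $(\SU_n,\Un_n,\Un_1)$, with $n\ge2$ and all groups quasi-split. The corresponding sequence of Chevalley models is exact and smooth, so the three Haar measures are compatible.

Let $\wt\pi$ be a discrete series representation of $\wt G(F)$. Its restriction to $G(F)$ is a finite direct sum of conjugates of a discrete series representation $\pi$, each with the same multiplicity $m$ (see \cite{Hen}). Let $\Delta\subset D(F)$ be the image of the stabilizer of the class of $\pi$. Let $X(\wt\pi)$ be the group of characters $\chi$ of $D(F)$ with $\wt\pi\otimes(\chi\circ\lambda)\cong\wt\pi$. Decomposing $\mathrm{End}_{G(F)}(\wt\pi)$ into eigenlines for $\wt G(F)$ gives
\begin{equation}\label{eq:X}
\#X(\wt\pi)=m^2\,[D(F):\Delta].
\end{equation}
Suppose that $m=1$. For a unit vector $v\in\pi$ and $h\in\wt G(F)$, Schur orthogonality gives
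\begin{equation}\label{eq:int}
\int_{G(F)}\lvert(\wt\pi(gh)v,v)\rvert^2\,dg=
\begin{cases}\deg(\pi)^{-1}&\text{if $\lambda(h)\in\Delta$,}\\0&\text{otherwise.}\end{cases}
\end{equation}

We begin with the similitude groups, and put $\phi=\phi_\pi$. The parameter $\wt\phi$ of $\wt\pi$ is a lift of $\phi$ along ${}^L\wt G\to{}^LG$. In positive characteristic it is the lift with $\wt\phi^\sss=\mathcal L(\wt\pi)$. This exists because $\mathcal L(\wt\pi)$ lifts $\mathcal L(\pi)$ and $\phi|_{\SL_2(\C)}$ lifts uniquely. In characteristic $0$ the parameter is specified in \cite{Xu2} up to a twist, and the result below holds for every lift.

\begin{thm}\label{thm:sim}
Conjecture \ref{conj} holds for $\GSp_{2n}$ and for quasi-split $\GSO_{2n}$.
\end{thm}

\begin{proof}
For $s\in S_\phi$ with a preimage $\wt s$ in the dual group of $\wt G$, write $\wt s\wt\phi\wt s^{-1}=\alpha(s)\wt\phi$. This defines a homomorphism $\alpha$ from $S_\phi$ to the characters of $F^\times$, which depends only on $\phi$. We claim that
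\begin{equation}\label{eq:claim}
m=1,\qquad X(\wt\pi)=\alpha(S_\phi).
\end{equation}
In characteristic $0$ this is proved in \cite{AP} and \cite[\S4]{Xu2}. (The latter works modulo the characters trivial on $\lambda(\wt G(F))$, which are the $\alpha(s)$ with $s$ central.) When $m=1$, a self-twisting operator acts on $\pi$ by a scalar. So \eqref{eq:claim} implies that every $\alpha(s)$ is trivial on $\Delta$.

Let $F$ have positive characteristic. Since $\mathcal L$ is compatible with twists and $\wt\phi^\sss$ determines $\wt\phi$, we have $X(\wt\pi)\subset\alpha(S_\phi)$. Let $h\in\wt G(F)$ stabilize the class of $\pi$, and lift it to an $R$-point $(h_i)$ of the similitude group. Then $h_i$ stabilizes the class of $\pi_i$ for almost all $i$. The $p$-adic case and the compatibility of Deligne's isomorphism with class field theory give $\alpha(s)(\lambda(h))=1$ for all $s$. Hence
\[
\#X(\wt\pi)\le\#\alpha(S_\phi)\le[F^\times:\Delta],
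\]
and \eqref{eq:claim} follows from \eqref{eq:X}.

Let $\varpi$ be a uniformizer of $F$, viewed in the centre, so that $\lambda(\varpi)=\varpi^2$. Integrate \eqref{eq:int} over $\Delta/\varpi^{2\Z}$ and divide by $\vol(F^\times/\varpi^\Z)$. Using the conjecture for $G$, we obtain
\[
\deg(\wt\pi)=\frac{[F^\times:\Delta]}{2}\deg(\pi)=\frac{\#\alpha(S_\phi)}{2\,\#S_\phi}\lvert\gamma(0,\Ad\circ\phi,\psi)\rvert=\frac{\lvert\gamma(0,\Ad\circ\phi,\psi)\rvert}{2\,\#\ker\alpha}.
\]
The dual group of $\wt G/\Gm$ is $\mathrm{Spin}_N(\C)$. Hence $\Ad\circ\wt\phi=\Ad\circ\phi$, and $S^\natural_{\wt\phi}$ is a double cover of $\ker\alpha$. Finally, $\overline S_{\wt\phi}$ is a quotient of $\ker\alpha$, so $\dim\rho_{\wt\pi}=1$.
\end{proof}

Now let $(G,\wt G)=(\SU_n,\Un_n)$. Put $\wt\phi=\phi_{\wt\pi}$, and let $\phi$ be its image in ${}^LG$, which is the parameter of $\pi$. Let $X$ be the group of characters of $\Un_1(F)$ that fix the class of $\wt\phi$ under twisting. There is an exact sequence
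\[
1\to S_{\wt\phi}/\{\pm1\}\to S_\phi\to X\to1 .
\]
In characteristic $0$, the packet of $\wt\phi$ is labelled $X$-equivariantly by the characters of $S_{\wt\phi}/\{\pm1\}$ \cite{Mok,CZ}. In positive characteristic we give $\wt\pi$ the label carried by almost all $\wt\pi_i$. This labelling is again bijective and $X$-equivariant.

Let $\epsilon$ be the label of $\wt\pi$, so that its stabilizer in $X$ is $X(\wt\pi)$. As for $\SL_n$, the constituents of $\wt\pi|_{G(F)}$ are to be labelled by the irreducible representations of $S_\phi$ lying above $\epsilon$. These need not be one-dimensional.

\begin{thm}\label{thm:SU}
Assume $p\ne2$. The constituents of $\wt\pi|_{\SU_n(F)}$ are equal in number to the irreducible representations $\rho$ of $S_\phi$ above $\epsilon$. For each such $\rho$ we have
\[
\deg(\pi)=\frac{\dim\rho}{\#S_\phi}\lvert\gamma(0,\Ad\circ\phi,\psi)\rvert .
\]
\end{thm}

\begin{proof}
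The group $\Un_1(F)$ is the product of a finite cyclic group and a pro-$p$ group. So $X(\wt\pi)$ has a cyclic Sylow $2$-subgroup, and every alternating pairing on it with values in $\{\pm1\}$ is trivial. We apply this twice.

First, let $A_\chi$ be a self-twisting operator for $\chi\in X(\wt\pi)$, and write $A_\chi A_{\chi'}=c(\chi,\chi')A_{\chi'}A_\chi$. By \cite[Chapitre 4]{MVW}, $\wt\pi^\vee\cong\wt\pi\circ\delta$ for an automorphism $\delta$ that inverts determinants. For the resulting bilinear form on $\wt\pi$, the adjoint of $A_\chi$ is a multiple of $A_{\chi^{-1}}$. Taking adjoints gives $c^2=1$, so $c=1$. Thus $\mathrm{End}_{G(F)}(\wt\pi)$ is commutative and $m=1$. By \eqref{eq:X} there are $\#X(\wt\pi)$ constituents.

Second, on the stabilizer of $\epsilon$ in $S_\phi$, the pairing $\epsilon([s,s'])$ takes values in $\{\pm1\}$ and factors through $X(\wt\pi)$. It is therefore trivial. By Clifford theory, there are $\#X(\wt\pi)$ irreducible representations above $\epsilon$, each of dimension $[X:X(\wt\pi)]$.

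Let $\eta$ be the quadratic character of $E/F$. Then $\Ad\circ\wt\phi=(\Ad\circ\phi)\oplus\eta$, and the conjecture for $\Un_1$ says that $\vol(\Un_1(F))=2/\lvert\gamma(0,\eta,\psi)\rvert$. Integrating \eqref{eq:int} over $\Un_1(F)$, we conclude that
\[
\deg(\pi)=\frac{\vol(\Un_1(F))}{\#X(\wt\pi)}\deg(\wt\pi)=\frac{2\,\lvert\gamma(0,\Ad\circ\phi,\psi)\rvert}{\#X(\wt\pi)\,\#S_{\wt\phi}}=\frac{[X:X(\wt\pi)]}{\#S_\phi}\lvert\gamma(0,\Ad\circ\phi,\psi)\rvert.\qedhere
\]
\end{proof}

\end{document}
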